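\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\aaa}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\XX}{\mathbb X}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hn}{\widehat{\mathfrak n}}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hP}{\widehat P}
\newcommand{\hW}{\widehat W}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\bQ}{\mathbf Q}
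\newcommand{\CS}{\mathsf{CS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inst}{\mathrm{inst}}
\newcommand{\pert}{\mathrm{pert}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\rU}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\inv}{^{-1}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Instantons and Chern--Simons theory on spherical space forms]
{K-theoretic Nekrasov partition functions of types $D$ and $E$ and Chern--Simons theory on spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-cyclic finite subgroup of $\SU(2)$, and let $K$ be the compact group of type $D$ or $E$ attached to it by the McKay correspondence.
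We prove that, for every $N$ and $0<|q|<1$, the $\rU(N)$ Chern--Simons state sum of $S^3/\Gamma$ equals a sum over the root lattice of K-theoretic Nekrasov partition functions of $K$, with instanton parameter $q^N$.
This is an exact form of large $N$ duality: it is an identity of convergent series, at finite $N$, in all the Coulomb parameters.
In particular the Hilbert series of the $E_8$-instanton moduli spaces give the perturbative $\rU(N)$ invariants of the Poincar\'e sphere for all $N$.

The proof shows that both sides solve the $Q$-system of the affine Dynkin diagram.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a non-cyclic finite subgroup $\Gamma\subset\SU(2)$, and let $K$ be the simply connected compact group with the same $ADE$ label.
Denote by $\cM^K_n$ the moduli space of framed $K$-instantons of charge $n$.
For orthogonal groups, Choy \cite{Choy} proved that the ADHM integral of Nekrasov and Shadchin \cite{NS} is the generating function of the Hilbert series of the spaces $\cM^K_n$.
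That description also makes sense for the exceptional groups, and we take it as the definition of the K-theoretic Nekrasov partition function.
String duality predicts that this function computes the Chern--Simons theory of $S^3/\Gamma$ \cite{GV}\cite{BB}.
Our aim is to turn the prediction into an exact identity and to prove it.

\subsection{Main result}\label{subsec: main}

The group $\Gamma/\{\pm1\}$ is a triangle group of type $(p_1,p_2,p_3)$, equal to $(2,2,r-2)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ for $K$ of type $D_r,E_6,E_7,E_8$.
The rank of $K$ is $r=p_1+p_2+p_3-2$.
We set
$$
\chi:=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}-1=\frac4{|\Gamma|}.
$$
The root lattice $Q$ of $K$ consists of the triples $\beta=(\beta^1,\beta^2,\beta^3)$, $\beta^m=(\beta^m_j)_{0\le j<p_m}\in\zz^{p_m}$, whose three coordinate sums agree.
The common sum is denoted by $\rk\beta$, and
$$
(\beta,\gamma)=\sum_{m=1}^3\beta^m\cdot\gamma^m-\rk\beta\,\rk\gamma .
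$$
Indeed $(e_0,e_0,e_0)$ and the vectors $e_j-e_{j-1}$ in the three slots form a basis with the star-shaped Dynkin diagram.
Let $\Phi$ be the set of roots, $W$ the Weyl group and $T=\Hom(Q,\cc^*)$.
We write a point $z\in T$ as $z^\beta=\prod_{m,j}w_{m,j}^{\beta^m_j}$ with $w_m\in(\cc^*)^{p_m}$.
The point $zq^\beta$ is defined by $(zq^\beta)^\gamma=z^\gamma q^{(\beta,\gamma)}$.

We first describe the instanton side.
The torus $T\times(\cc^*)^2$ acts on $\cM^K_n$ through the framing and the plane.
The character $Z_n(z;t_1,t_2)$ of $\cc[\cM^K_n]$ is a rational function, and we will see that it has no pole along $t_1t_2=1$.
For $0<|q|<1$ let $Z_n(z):=Z_n(z;q,q\inv)$ and
$$
Z^\inst(z;\fq):=\sum_{n\ge0}Z_n(z)\fq^n,\qquad
Z^\pert(z):=\prod_{k\ge1}\Big((1-q^k)^{r+1}\prod_{\alpha\in\Phi}(1-q^kz^\alpha)\Big)^{-k}.
$$
For $N\in\zz_{\ge0}$ we form the dual partition function (cf.\ \cite{NO})
\begin{equation}\label{eq: tau}
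\tau_N(z):=\sum_{\beta\in Q}z^{N\beta}q^{N(\beta,\beta)/2}\,Z^\pert(zq^\beta)\,Z^\inst(zq^\beta;q^N).
\end{equation}

Next we describe the Chern--Simons side.
Let $\theta(x)=\prod_{k\ge1}(1+q^{k-1/2}x)(1+q^{k-1/2}x\inv)$.
Put $p_0=1$ and $w_{0,0}=1$.
For $m=0,1,2,3$ and a highest weight $\mu=(\mu_1\ge\dots\ge\mu_N)\in\zz^N$ of $\rU(N)$, define
$$
\prod_{0\le j<p_m}\theta(xw_{m,j})=\sum_{n\in\zz}g_m(n)x^n,\qquad
C^m_\mu:=\det\big(g_m(\mu_a-a+b)\big)_{a,b=1}^N .
$$
The \emph{state sum} of $S^3/\Gamma$ is
\begin{equation}\label{eq: CS}
\CS_N(z):=\sum_\mu\frac{C^1_\mu\,C^2_\mu\,C^3_\mu}{C^0_\mu},\qquad \CS_0:=1.
\end{equation}
The name is explained in \S\ref{subsec: CS}.
The sum depends only on $(z,q)$ and is holomorphic on $T\times\{0<|q|<1\}$.
Let $\cR$ be the dense open subset where $|z^\alpha|\notin|q|^\zz$ for all $\alpha\in\Phi$.

\begin{thm}\label{th: main}
$(1)$
On $\cR$, each $Z_n$ is holomorphic and $Z^\inst(z;\fq)$ is an entire function of $\fq$.
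The series \eqref{eq: tau}, summed over $\beta$ and $n$, converges absolutely and locally uniformly.

$(2)$
For every $N\ge0$ we have $\CS_N(z)=\tau_N(z)$ on $\cR$.
\end{thm}

The next two subsections read this identity in the two directions.

\subsection{Chern--Simons invariants of $S^3/\Gamma$}\label{subsec: CS}

Up to orientation, $S^3/\Gamma$ is obtained by surgery on an unknot with framing $1$ and three meridians with framings $p_1,p_2,p_3$.
Its Witten--Reshetikhin--Turaev invariant is therefore a sum of the shape \eqref{eq: CS}, with the matrix element $(ST^{p_m}S)_{0\mu}$ of the modular group in place of $C^m_\mu$.
This matrix element is a sum of determinants of Gaussians $q^{n^2/2p_m}$, one for each flat connection on a lens space \cite{HT}\cite{Ma}.
Up to an exponential, $g_m(n)$ is the same Gaussian times a $p_m$-periodic function of $n$.
So \eqref{eq: CS} is the surgery formula with $q$ moved inside the unit disc, the level truncation removed, and the flat connections weighted by parameters.
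This interpretation is not used in the proofs.

The contribution of the trivial connection has a rigorous meaning.
By Bar-Natan--Lawrence \cite{BL} and Mari\~no \cite{Ma}, the $\mathfrak{sl}_N$ evaluation of the Le--Murakami--Ohtsuki (LMO) invariant of $S^3/\Gamma$ is, up to an explicit prefactor, the expansion at $\hbar=0$ of
$$
I_N(\hbar):=\Big(\frac\chi{2\pi\hbar}\Big)^{N/2}\int_{\rr^N}e^{-\chi|x|^2/2\hbar}J(x)\,dx,\qquad
J(x):=\prod_{a<b}\frac{\prod_{m=1}^32\sinh\frac{x_a-x_b}{2p_m}}{2\sinh\frac{x_a-x_b}2}.
$$
Let $\sum a_i\alpha_i$ be the highest root, written in terms of simple roots.

\begin{cor}\label{cor: LMO}
Let $q=e^{-\hbar}$ and $z^{\alpha_i}=q^{a_i/|\Gamma|}$.
For each $N\ge1$ there is $\epsilon>0$ such that, as $\hbar\to+0$,
$$
\frac{\tau_N(z)}{\tau_1(z)^N}=\frac{q^{\chi N(N^2-1)/24}}{N!}\,I_N(\hbar)+O(e^{-\epsilon/\hbar}).
$$
\end{cor}

Thus the LMO invariants of the Poincar\'e sphere, for all $\mathfrak{sl}_N$, come from $E_8$-instantons at the point $z^{\alpha_i}=q^{a_i/120}$.

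\subsection{Hilbert series of the instanton moduli spaces}

The state sum is visibly symmetric only under $S_{p_1}\times S_{p_2}\times S_{p_3}$, and it involves no moduli space.
The theorem gives it a larger symmetry and recovers every $Z_n$ from it.

\begin{cor}\label{cor: Hilbert}
$\CS_N$ is invariant under $W$.
On $\cR$ the series $\sum_N\CS_N(z)\xi^N$ continues to a meromorphic function of $\xi\in\cc$.
If moreover $z^\beta\notin q^\zz$ for all $\beta\ne0$, then
$$
Z^\pert(z)\,Z_n(z)=\lim_{\xi\to q^{-n}}(1-q^n\xi)\sum_{N\ge0}\CS_N(z)\xi^N .
$$
\end{cor}

\begin{rmk}
Here is a numerical check.
Let $V_k$ be the irreducible representation whose highest weight is $k$ times the highest root.
Then $\cc[\cM^K_1]=\cc[\cc^2]\otimes\bigoplus_kV_k$, and Weyl's formula gives
$\tau_N=Z^\pert-q^{N+1}\sum_{k=0}^{N+1}\operatorname{ch}V_k+O(q^{N+2})$.
For $D_4$, $N=2$ and $z=1$ this is
$$
1+29q+493q^2+(6264-1-28-300-1925)q^3+\cdots.
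$$
Direct summation of \eqref{eq: CS} gives $1+29q+493q^2+4010q^3+\cdots$, in agreement.
\end{rmk}

\subsection{Further motivation and earlier work}

Gopakumar and Vafa \cite{GV} found large $N$ duality for $S^3$.
For lens spaces the dual is the local Calabi--Yau threefold that engineers $\SU(p)$ gauge theory \cite{AKMV}.
The closest earlier work is that of Borot and Brini \cite{BB}.
For general $\Gamma$ they proposed a chain of dualities linking Chern--Simons theory on $S^3/\Gamma$, topological strings, the five-dimensional gauge theory of $K$, and the relativistic Toda chain.
The results of \cite{BE}\cite{BB}\cite{Br} identify the spectral curve of the integral $I_N$ with a Toda curve, and so concern the $1/N$ expansion at the trivial connection.
Theorem \ref{th: main} establishes the link with the instanton partition function itself, at finite $N$ and in all $r$ Coulomb parameters.
As far as we know, no such identity was available for a non-cyclic $\Gamma$.
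We do not treat Gromov--Witten invariants, roots of unity, or the refined case $t_1t_2\neq1$.

In the cyclic case $p_3=1$, the sum \eqref{eq: CS} collapses to one Toeplitz determinant, and $Z_n$ is a sum over Young diagrams.
Neither simplification is available in types $D$ and $E$.

A second motivation comes from $q$-Painlev\'e theory.
Bilinear equations for lattice sums of five-dimensional Nekrasov functions were proposed for $\SU(2)$ in \cite{BS} and for $\SU(p)$ in \cite{BGM}.
Four-dimensional analogues for other groups are studied in \cite{BGT}.
Five-dimensional equations in types $D$ and $E$ are a step in our proof.

\subsection{The affine $Q$-system}

The two sides of the theorem are compared through the recursion
\begin{equation}\label{eq: Q}
P_{i,N+1}P_{i,N-1}=P_{i,N}^2-z_i^N\prod_{j\sim i}P_{j,N}\quad(N\ge1),\qquad P_{i,0}=1 .
\end{equation}
Here $i$ runs over the vertices of the \emph{affine} Dynkin diagram, $j\sim i$ means adjacency, and $z_i=z^{\alpha_i}$ with $z^\delta=q$.
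For finite diagrams this is the $Q$-system of Kirillov and Reshetikhin (see \cite{KNT}).
Each side of the theorem turns out to be the component $i=0$ of a solution.

On the instanton side we write the monopole formula as conjugation by a product of quantum dilogarithms.
This is modelled on the formulas for line defects in \cite{CGS} and on the quantum $Q$-system of \cite{DK}.
In finite type, the relation between $Q$-systems and the affine Grassmannian is the subject of \cite{CW}.

On the Chern--Simons side we realize the state sum as a generalized minor of an operator commuting with an affine Coxeter element.
The recursion is then the minor identity of Fomin and Zelevinsky \cite{FZ1}, as it is in finite type \cite{Wi}.
The idea of building vertex operators from the K-group of the orbifold $\pp^1/\Gamma$ appears in \cite{MST}.

The initial values $P_{i,1}$ of the two solutions are hard to compare.
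We avoid this by a rigidity argument, which uses only the quasi-periodicity of $\CS_N$ and its convergence as $N\to\infty$.

\subsection{Contents}

In \S\ref{sec: proof} we fix a chamber for the affine root system, state the two key lemmas (Lemmas \ref{lem: instanton} and \ref{lem: CS}), and deduce the theorem and its corollaries.
These lemmas are proved in \S\ref{sec: instanton} and \S\ref{sec: CS}, which are independent of each other.
Appendix \ref{app: monopole} proves the monopole formula for $\cM^K_n$.

\section{The affine $Q$-system and the proof of Theorem \ref{th: main}}\label{sec: proof}

The first two subsections expand the state sum as a power series in the affine simple roots.
The key lemmas are stated in \S\ref{subsec: key}, and the results of the introduction are proved in \S\S\ref{subsec: proof}--\ref{subsec: cor}.

\subsection{The McKay chamber}\label{subsec: chamber}

Let $\XX=[\pp^1/(\Gamma/\{\pm1\})]$.
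It has orbifold points $o_1,o_2,o_3$ of orders $p_1,p_2,p_3$.
Let $o_0$ be an ordinary point.
Every line bundle on $\XX$ has the form
$$
\cO(n_0;n_1,n_2,n_3):=\cO(n_1o_1+n_2o_2+n_3o_3-n_0o_0),
$$
with the relations $p_mo_m\sim o_0$.
By \cite{GL}, the group $K_0(\XX)$ with its symmetrized Euler form is the affine root lattice $\hQ=Q\oplus\zz\delta$.
Here $\delta$ is the class of $o_0$, $\rk$ is the rank, and the $\delta$-coordinate is the Euler characteristic.
For $\bj=(j_1,j_2,j_3)$ with $0\le j_m<p_m$ we have
$$
[\cO(n_0;\bj)]=\beta_\bj+(1-n_0)\delta,\qquad \beta_\bj:=(e_{j_1},e_{j_2},e_{j_3}).
$$
We thus identify line bundles with the affine roots of rank one.
Let $c$ be the automorphism of $\hQ$ given by tensoring with the tangent bundle $\cO(1;1,1,1)=\cO_{\pp^1}(2)$.

Let $\varrho_i$ $(i\in I)$ be the irreducible representations of $\Gamma$, with $\varrho_0$ trivial, and let $a_i=\dim\varrho_i$.
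Call $i$ even or odd according to the action of $-1$.
Following \cite{Ki}, set
$$
\alpha_i:=[\cO_{\pp^1}\otimes\varrho_i]\quad(i\text{ even}),\qquad
\alpha_i:=-[\cO_{\pp^1}(-1)\otimes\varrho_i]\quad(i\text{ odd}).
$$
Let $\hQ_+=\sum\zz_{\ge0}\alpha_i$.
Let $s_i$ be the reflection in $\alpha_i$, and let $c_+$ (resp.\ $c_-$) be the product of the $s_i$ over even (resp.\ odd) $i$.

\begin{lem}\label{lem: chamber}
$(1)$ The $\alpha_i$ form a system of simple roots of $\hQ$.
We have $\delta=\sum a_i\alpha_i$ and $\alpha_i\in Q$ for $i\ne0$.
Classes of torsion sheaves lie in $\hQ_+$.

$(2)$ $c=c_+c_-$.

$(3)$ The roots of positive rank are the classes $[\cO_{\pp^1}(k)\otimes\varrho_i]$ with $k$ of the parity of $i$.
Such a root is positive if and only if $k\ge0$.
\end{lem}

We call $k$ the \emph{twist} of the root. It is raised by $2$ under $c$.

\proof
By Beilinson's resolution the $\alpha_i$ form a basis.
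The $\alpha_i$-coordinate of a sheaf $F$ is the Euler pairing $\langle\cO_{\pp^1}\otimes\varrho_i,F\rangle$ for even $i$, and $\langle\cO_{\pp^1}(1)\otimes\varrho_i,F\rangle$ for odd $i$.
The Gram matrix is the Cartan matrix of the McKay graph.
This gives (1) and the last assertion of (3).

The Euler sequence gives $c_+c_-\alpha_i=-[\cO_{\pp^1}(1)\otimes\varrho_i]$ for odd $i$, and $c_-c_+\alpha_i=[\cO_{\pp^1}(-2)\otimes\varrho_i]$ for even $i$.
Hence $c_+c_-$ agrees with $c$ on the basis of bundles of twists $-1$ and $-2$.

Let $\gamma$ be a root of positive rank.
Positive roots have nonnegative degree, and $\deg c^k\gamma\to\pm\infty$ as $k\to\pm\infty$.
So $c^k\gamma>0>c^{k-1}\gamma$ for some $k$.
The positive roots made negative by $c_-c_+$ are $\alpha_i$ for even $i$ and $c_+\alpha_i=[\cO_{\pp^1}(1)\otimes\varrho_i]$ for odd $i$.
This proves (3).
\qed\vskip.3cm

Let $\hP=\bigoplus\zz\Lambda_i\oplus\zz\delta$ be the weight lattice, so that $(\Lambda_i,\alpha_j)=\delta_{ij}$ and
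\begin{equation}\label{eq: alpha}
2\Lambda_i-\alpha_i=\sum_{j\sim i}\Lambda_j-\delta_{i0}\delta .
\end{equation}
We write $z^\gamma=e^{-\gamma}$ for $\gamma\in\hQ$, with $z^\delta=q$ and $z_i=z^{\alpha_i}$.
The affine Weyl group $\hW$ is generated by $W$ and the translations
$$
\mathsf t_\beta\gamma=\gamma+(\beta,\gamma)\delta\quad(\gamma\in\hQ),\qquad
\mathsf t_\beta\Lambda_0=\Lambda_0-\beta-\tfrac12(\beta,\beta)\delta .
$$
On functions of $(z,q)$, the translation $\mathsf t_\beta$ is the substitution $z\mapsto zq^\beta$.

Let $R=\cc[[z_i:i\in I]]$, with maximal ideal $\fm$, and let $\DD$ be the polydisc $|z_i|<1$.
The set $\cR$ is the union of the $\hW$-translates of $\DD\cap\{q\ne0\}$.
Finally let $\Sigma_k:=(c^k-1)/(c-1)$, a Laurent polynomial in $c$, for $k\in\zz$.

\subsection{The state sum as a power series}\label{subsec: series}

Put $\omega_{m,j+kp_m}:=q^{k+1/2}w_{m,j}$, so that
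\begin{equation}\label{eq: product}
\sum_ng_m(n)x^n=\prod_{n\ge0}(1+x\omega_{m,n})\prod_{n<0}(1+x\inv\omega_{m,n}\inv).
\end{equation}
For a line bundle $\ell=\cO(n_0;n_1,n_2,n_3)$ we have
\begin{equation}\label{eq: zl}
z^\ell=\omega_{1,n_1}\omega_{2,n_2}\omega_{3,n_3}/\omega_{0,n_0}.
\end{equation}
Each ratio $\omega_{m,n}/\omega_{m,n-1}$ is the monomial of a simple torsion sheaf, so it lies in $\fm$.
Define $\omega_m^{[n]}$ for $n\in\zz$ by $\omega_m^{[0]}=1$ and $\omega_m^{[n+1]}=\omega_m^{[n]}\omega_{m,n}$.
By \eqref{eq: product}, $\bar g_m(n):=g_m(n)/\omega_m^{[n]}$ lies in $1+\fm$ and is $p_m$-periodic in $n$.

\begin{lem}\label{lem: state sum}
$(1)$ The sum \eqref{eq: CS} converges locally uniformly on $T\times\{0<|q|<1\}$.
The coefficient of each power of $q$ is a Laurent polynomial on $T$.

$(2)$ $e^{N\Lambda_0}\CS_N$ is invariant under all translations $\mathsf t_\beta$.

$(3)$ The Laurent expansion of $\CS_N$ lies in $1+\fm$, and it converges $\fm$-adically as $N\to\infty$.
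\end{lem}

\proof
(1) By the triple product identity,
$$
g_m(n)=(q;q)_\infty^{-p_m}\sum_{b\in\zz^{p_m},\ \sum b_j=n}q^{b\cdot b/2}w_m^b .
$$
So $C^m_\mu$ has size $O(|q|^{|\mu|^2/2p_m-O(|\mu|)})$, and its order in $q$ obeys the same bound.
Vandermonde's formula gives
\begin{equation}\label{eq: C0}
C^0_\mu=(q;q)_\infty^{-N}q^{|\mu|^2/2}\prod_{a<b}(1-q^{\mu_a-\mu_b+b-a}).
\end{equation}
Both claims follow from $\chi>0$.

(2) Let $k=\rk\beta$.
On the $\mu$-th term, $z\mapsto zq^\beta$ acts as the substitution $w_{m,j}\mapsto q^{\beta^m_j}w_{m,j}$ followed by multiplication by $q^{-k\sum\mu_a}$.
The substitution sends $C^m_\mu$ to $q^{-N\beta^m\cdot\beta^m/2}w_m^{-N\beta^m}C^m_{\mu+(k^N)}$.
By \eqref{eq: C0}, the $\mu$-th term therefore goes to $z^{-N\beta}q^{-N(\beta,\beta)/2}$ times the term of $\mu+(k^N)$.

(3) Truncate \eqref{eq: product} to $-M\le n<M$, with $M$ large.
By the dual Jacobi--Trudi formula, $C^m_\mu/\prod_a\omega_m^{[\mu_a]}$ becomes an irreducible character of $\GL_{2M}$ in the variables $\omega_{m,n}$, divided by its highest monomial.
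Its Dynkin labels are the multiplicities $d_k=\#\{a:\mu_a=k\}$.
Such a normalized character lies in $1+\fm$.
Modulo $\fm^d$ it depends only on the numbers $\min(d_k,d)$, because the module is presented by the relations $f_k^{d_k+1}=0$ on the highest vector.
Both properties persist as $M\to\infty$.

By \eqref{eq: zl}, the $\mu$-th term of \eqref{eq: CS} then lies in $z^{\sum_a\Sigma_{\mu_a}\alpha_0}(1+\fm)$.
By Lemma \ref{lem: chamber} (3), $\Sigma_k\alpha_0$ is a sum of $|k|$ positive roots.
So modulo $\fm^d$ only the $\mu$ with $\sum|\mu_a|<d$ contribute, and the sum is independent of $N\ge2d$.
\qed\vskip.3cm

\subsection{Two solutions of the $Q$-system}\label{subsec: key}

For $i\in I$ let $R_i:=\cc(z_i)[[z_j:j\ne i]]$.
The reflection $s_i$ acts on $R_i$.
We regard both $R$ and $R_i$ as subrings of $\cc((z_i))[[z_j:j\neq i]]$.

\begin{lem}\label{lem: instanton}
There are holomorphic functions $b_{i,v}$ on $\DD$ $(i\in I,\ v\in\hQ_+)$ with the following properties.

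$(1)$ $b_{i,v}\in z^vR$ and $b_{i,0}\in1+\fm$.
The series $\sum_vb_{i,v}y^v$ converges absolutely and locally uniformly for $(z,y)\in\DD\times\cc^I$.

$(2)$ The functions $P_{i,N}:=\sum_vb_{i,v}z^{Nv}$ solve \eqref{eq: Q}.

$(3)$ Write $v\in\hQ$ as $\beta+(\frac12(\beta,\beta)+n)\delta$ with $\beta\in Q$ and $n\in\zz$.
If $n\ge0$, then $v\in\hQ_+$ and $b_{0,v}=Z^\pert(zq^\beta)Z_n(zq^\beta)$.
All other $b_{0,v}$ vanish.

$(4)$ For $i\ne0$, $P_{0,N}$ is an $s_i$-invariant element of $R_i$.
\end{lem}

\begin{lem}\label{lem: CS}
There are a constant $\zeta\in\cc^*$ and units $P'_{i,N}\in R^\times$ which solve \eqref{eq: Q} with the coefficient $z_0^N$ replaced by $(\zeta z_0)^N$, and such that $P'_{0,N}\in\cc^*\cdot\CS_N$ for every $N\ge0$.
\end{lem}

\subsection{Proof of Theorem \ref{th: main}}\label{subsec: proof}

The function $Z^\pert$ has neither zeros nor poles on $\cR$.
Both $Z^\pert$ and $Z_n$ are $W$-invariant, so $\hW$ permutes the terms of $e^{N\Lambda_0}\tau_N$.
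Part (1) of the theorem therefore follows from Lemma \ref{lem: instanton} (1), (3).
We also get $\tau_N=P_{0,N}$ on $\DD$.
We now prove $\CS_N=P_{0,N}$ in $R$.

\emph{Step 1: the two solutions differ by a change of variables.}
For units $L_i\in R^\times$ put $\varepsilon_i=\zeta^{\delta_{i0}}L_i^{-2}\prod_{j\sim i}L_j$.
Then $L_i^NP_{i,N}(\varepsilon z)$ satisfies the same recursion as $P'_{i,N}$.
Since $P_{i,1}\in1+\fm$, the equations $L_i=P'_{i,1}/P_{i,1}(\varepsilon z)$ can be solved by $\fm$-adic iteration.
With this choice the two solutions agree for $N=0,1$, hence for all $N$.
Normalizing constant terms, we obtain a unit $L$ with
\begin{equation}\label{eq: change}
\CS_N=\sum_vb_{0,v}(\varepsilon z)\,(L\varepsilon^v)^Nz^{Nv}\qquad(N\ge0).
\end{equation}

\emph{Step 2: the change of variables is trivial.}
Let $\gamma=\Lambda_0-\mathsf t_\beta\Lambda_0$ for some $\beta\in Q$, and let $\nu\in\hQ$.
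By Lemma \ref{lem: state sum} (2), the coefficient of $z^{N\gamma+\nu}$ in $\CS_N$ equals that of $z^{\mathsf t_{-\beta}\nu}$.
So by Lemma \ref{lem: state sum} (3),
\begin{equation}\label{eq: stable}
\text{the coefficient of $z^{N\gamma+\nu}$ in $\CS_N$ is independent of $N$ for large $N$.}
\end{equation}

The affine Dynkin diagram is a tree.
Take a simple path $0=i_1,i_2,\dots$ in it, and put $\gamma_k=\alpha_{i_1}+\dots+\alpha_{i_k}$ and $\gamma_0=0$.
In the notation of Lemma \ref{lem: instanton} (3), each $\gamma_k$ has $n=0$.
So $b_{0,\gamma_k}\ne0$, and \eqref{eq: stable} applies to $\gamma_k$.
Suppose that $0\le v\le\gamma_k$ and $b_{0,v}\ne0$.
Then the $\alpha_0$-coefficient of $v$ is at least $\frac12(v,v)$, which is the number of connected components of the support of $v$.
Hence $v$ is one of $\gamma_0,\dots,\gamma_k$.

We show by induction on $k$ that $u_k:=L\varepsilon^{\gamma_k}$ equals $1$.
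Let $\mathsf s$ be the shift $N\mapsto N+1$, and apply $\prod_{l<k}(\mathsf s-z^{\gamma_l})$ to \eqref{eq: change}.
The left side keeps the property \eqref{eq: stable} for $\gamma_k$.
On the right side the terms $v=\gamma_l$ with $l<k$ disappear, by the induction hypothesis.
The term $v=\gamma_k$ becomes $f\,u_k^Nz^{N\gamma_k}$, where $f\in R$ is nonzero and independent of $N$.
The remaining terms have $v\not\le\gamma_k$.
For fixed $\nu$ and large $N$ they do not contain $z^{N\gamma_k+\nu}$.
It follows that $fu_k^N$ converges in $R$, so $f(u_k-1)u_k^N\to0$.
Since $u_k$ is a unit and $R$ is a domain, $u_k=1$.

Every vertex lies on such a path.
Thus $L=1$ and all $\varepsilon_i=1$, and $\CS_N=\tau_N$ on $\DD$.

\emph{Step 3: the other alcoves.}
Let $i\ne0$.
By Lemma \ref{lem: state sum} (1), the coefficients of $\CS_N$ as a series in the $z_j$ $(j\ne i)$ are polynomials in $z_i$.
So Lemma \ref{lem: instanton} (4) says that the Laurent expansion of $\CS_N$ is $s_i$-invariant term by term.
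Hence $e^{N\Lambda_0}\CS_N$ is $\hW$-invariant, as is $e^{N\Lambda_0}\tau_N$.
The identity therefore holds on all of $\cR$.
\qed\vskip.3cm

\subsection{Proofs of the corollaries}\label{subsec: cor}

The $W$-invariance in Corollary \ref{cor: Hilbert} was shown in Step 3.
The rest of that corollary follows from
$$
\sum_N\tau_N\xi^N=\sum_{\beta,n}\frac{Z^\pert(zq^\beta)Z_n(zq^\beta)}{1-\xi z^\beta q^{(\beta,\beta)/2+n}},
$$
where the numerators are absolutely summable by Theorem \ref{th: main} (1).

For Corollary \ref{cor: LMO}, take $\omega_{m,n}=q^{(n+1/2)/p_m}$ and then multiply all $w_{1,j}$ by $q^{-\chi/4}$.
By \eqref{eq: zl}, $z^\gamma=q^{\deg\gamma+\chi\rk\gamma/4}$.
Since $\cO_{\pp^1}(2)$ has degree $\chi$ on $\XX$, this gives $z_i=q^{a_i/|\Gamma|}$ for all $i$.
Before the rescaling, $g_m(n)$ is proportional to $q^{n^2/2p_m}$.
Put $\rho_a=\frac{N+1}2-a$ and $\lambda=\mu+\rho$.
Weyl's denominator formula gives
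$$
\det\big(q^{(\mu_a-a+b)^2/2p}\big)=q^{(|\lambda|^2+|\rho|^2)/2p}\prod_{a<b}2\sinh\frac{\hbar(\lambda_a-\lambda_b)}{2p}.
$$
The function $J$ is symmetric, translation invariant, and zero on the diagonals.
Therefore
$$
\frac{\CS_N}{\CS_1^N}=\frac{q^{\chi|\rho|^2/2}}{N!}\,
\frac{\sum_{\lambda\in\rho+\zz^N}q^{\chi\sum_a(\lambda_a-1/4)^2/2}J(\hbar\lambda)}{\big(\sum_{n\in\zz}q^{\chi(n-1/4)^2/2}\big)^N}.
$$
Apply Poisson summation to the numerator and the denominator.
The zero modes give the stated main term.
The function $J$ is holomorphic, with at most exponential growth, in a tube around $\rr^N$.
Shifting the contour inside this tube bounds the sum of the other modes by $O(e^{-\epsilon/\hbar})$.
\qed\vskip.3cm

\section{Bilinear equations for the monopole formula: proof of Lemma \ref{lem: instanton}}\label{sec: instanton}

We recall the monopole formula in \S\ref{subsec: monopole} and derive bilinear equations for it in \S\ref{subsec: dilog}.
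These equations give convergence (\S\ref{subsec: entire}) and Weyl symmetry (\S\ref{subsec: Weyl}).
The initial condition of \eqref{eq: Q} is obtained in \S\ref{subsec: Hua}.

\subsection{The monopole formula}\label{subsec: monopole}

For $\gamma=\sum d_i\alpha_i\in\hQ_+$ let $(t)_\gamma=\prod_i\prod_{a=1}^{d_i}(1-t^a)$.
For a dominant weight $\lambda$ and $v\in\hQ_+$ set
\begin{equation}\label{eq: monopole}
H^\lambda_v(z;t):=\sum_{(\gamma_k)}\frac{t^{d}\,z^{\sum k\gamma_k}}{\prod_k(t)_{\gamma_k}},\qquad
2d=\sum_k|k|(\lambda,\gamma_k)-\sum_{k>l}(k-l)(\gamma_k,\gamma_l).
\end{equation}
The sum runs over the sequences $(\gamma_k)_{k\in\zz}$ in $\hQ_+$ with $\sum\gamma_k=v$.
This is the monopole formula of the affine quiver with dimension vector $v$ and framing $\lambda$.
The vector $\gamma_k$ counts the magnetic charges equal to $k$.

We read \eqref{eq: monopole} as a rational function.
Fix the ordered list of the nonzero $\gamma_k$, and the number of them with $k>0$.
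There are finitely many such choices.
For each, the sum over the positions $k$ is a product of geometric series with ratios $t^az^{\pm\gamma}$, $0<\gamma\le v$, and we replace these series by their sums.

\begin{prop}\label{prop: monopole}
$Z_n(z;t_1,t_2)=H^{\Lambda_0}_{n\delta}(z';t_1t_2)$, where each $z'_i$ is a monomial that restricts to $z_i$ at $t_1=t_2\inv=q$.
\end{prop}

This formula was predicted in \cite{CFHM}, and its type $A$ analogue follows from \cite{NT}.
We do not know a published proof in types $D$ and $E$, so we give one in Appendix \ref{app: monopole}.

\subsection{Conjugation by quantum dilogarithms}\label{subsec: dilog}

Consider series $\sum f_\mu D^\mu$ supported in finite unions of cones $\lambda-\hQ_+\subset\hP$.
The coefficients are rational functions of the $e^\nu$ and of a fixed root of $t$.
The product is defined by $D^\mu e^\nu=t^{(\mu,\nu)}e^\nu D^\mu$.
Write $[fD^\mu]$ for $f'D^\mu$, where $f'$ is obtained from $f$ by $e^\nu\mapsto t^{(\mu,\nu)/2}e^\nu$.
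The elements $X_k^\mu:=[e^{k\mu}D^\mu]$ satisfy
\begin{equation}\label{eq: X}
X_{k_1}^{\mu_1}\cdots X_{k_s}^{\mu_s}=t^{-\frac12\sum_{a<b}(k_a-k_b)(\mu_a,\mu_b)}\big[e^{\sum k_a\mu_a}D^{\sum\mu_a}\big].
\end{equation}
Let $\sigma$ be the automorphism which fixes the coefficients and sends $X_k^\mu$ to $X_{k+1}^\mu$.
Put
$$
\EE_k:=\sum_{\gamma\in\hQ_+}\frac{X_k^{-\gamma}}{(t)_\gamma}=\prod_{i\in I}(X_k^{-\alpha_i};t)_\infty\inv,\qquad
S_+:=\cdots\EE_2\EE_1,\qquad S_-:=\EE_0\EE_{-1}\cdots .
$$
The coefficients of $S_+$ (resp.\ $S_-$) are power series in the $z_i$ (resp.\ $z_i\inv$).
They are expansions of rational functions, and we replace them by these functions.
By \eqref{eq: X},
$$
S_+D^\lambda S_-=\sum_v[H^\lambda_vD^{\lambda-v}].
$$
We have $S_+=\sigma(S_+)\EE_1$ and $\sigma(S_-)=\EE_1S_-$.
So $S_+S_-$ is fixed by $\sigma$.
But $\sigma$ multiplies the coefficient of $D^{-v}$ by a non-constant monomial when $v\ne0$.
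Hence $S_+S_-=1$, and
\begin{equation}\label{eq: conj}
\bQ_i:=\sum_v[H^{\Lambda_i}_vD^{\Lambda_i-v}]=S_+D^{\Lambda_i}S_+\inv .
\end{equation}

\begin{lem}\label{lem: bilinear}
$H^{\Lambda_i}_v$ has no pole along $t=1$, and $H_{i,v}:=H^{\Lambda_i}_v(z;1)$ lies in $z^vR$.
The series $F_i(y):=\sum_vH_{i,v}y^v$ satisfy
\begin{equation}\label{eq: bilinear}
F_i(zy)F_i(z\inv y)=F_i(y)^2-y_i\prod_{j\sim i}F_j(y),
\end{equation}
where $zy=(z_jy_j)_{j\in I}$.
They form the only solution in $\cc(z)[[y]]$ with constant terms $1$.
\end{lem}

\proof
Conjugation by $\EE_k$ multiplies a monomial by finitely many factors $(1-t^aX_k^{-\alpha_j})^{\pm1}$.
So by \eqref{eq: conj}, the Taylor series of $H^{\Lambda_i}_v$ in $z$ is divisible by $z^v$, and its coefficients are Laurent polynomials in the root of $t$.
The denominator of $H^{\Lambda_i}_v$ is a product of factors $1-t^a$ and $1-t^az^\gamma$.
Those of the first kind must therefore cancel.

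By \eqref{eq: X}, $\EE_1$ commutes with $X_1^{\Lambda_i}$, and $\EE_0X_{-1}^{\Lambda_i}\EE_0\inv=X_{-1}^{\Lambda_i}(1-D^{-\alpha_i})$.
Hence
$$
\sigma(\bQ_i)=S_+X_1^{\Lambda_i}S_+\inv,\qquad
\sigma\inv(\bQ_i)=S_+X_{-1}^{\Lambda_i}(1-D^{-\alpha_i})S_+\inv .
$$
Since $D^\delta$ commutes with $S_+$, the relation \eqref{eq: alpha} gives
\begin{equation}\label{eq: quantum Q}
t^{(\Lambda_i,\Lambda_i)}\sigma(\bQ_i)\,\sigma\inv(\bQ_i)=\bQ_i^2-D^{-\delta_{i0}\delta}\prod_{j\sim i}\bQ_j .
\end{equation}
At $t=1$, with $y^v=D^{-v}$, this is \eqref{eq: bilinear}.

The coefficient of $y^v$ in \eqref{eq: bilinear} reads
\begin{equation}\label{eq: recursion}
(1-z^v)^2H_{i,v}=\sum_{0<v'<v}(z^v-z^{2v'})H_{i,v'}H_{i,v-v'}-z^v\operatorname{Coeff}_{y^v}\Big(y_i\prod_{j\sim i}F_j\Big).
\end{equation}
This proves uniqueness.
\qed\vskip.3cm

\subsection{Convergence}\label{subsec: entire}

\begin{lem}\label{lem: entire}
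Each $F_i$ is holomorphic on $\DD\times\cc^I$.
\end{lem}

\proof
Let $|z_j|<\rho<1$ for all $j$.
By \eqref{eq: recursion}, $F_i-1$ is majorized by the solution $f_i$, vanishing at $y=0$, of
$$
(1-\rho)^2f_i=2f_i^2+y_i\prod_{j\sim i}(1+f_j).
$$
This solution is analytic by the implicit function theorem.
So the $F_i$ are holomorphic and nonzero for small $y$, uniformly in $z$.

The functions $x_{i,N}=F_i(z^Ny)$ satisfy
$$
x_{i,N+1}x_{i,N-1}=x_{i,N}^2+u_{i,N}\prod_{j\sim i}x_{j,N},\qquad u_{i,N}=-y_iz_i^N.
$$
As observed by Kedem \cite{Ke}, these are cluster mutations for the exchange matrix $\left(\begin{smallmatrix}0&-C\\C&0\end{smallmatrix}\right)$, where $C$ is the Cartan matrix.
Indeed, mutating at all vertices of one layer negates this matrix, because $C$ is symmetric.
The exchange pattern axiom for the coefficients amounts to $u_{i,N+1}u_{i,N-1}=u_{i,N}^2$, which holds.
By the Laurent phenomenon \cite[Theorem 3.1]{FZ2}, $x_{i,0}$ is a Laurent polynomial in $x_{j,M},x_{j,M+1},y_j,z_j$ $(j\in I)$ for every $M$.

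Given a bounded polydisc in $y$, take $M$ so large that the $x_{j,M}$ and $x_{j,M+1}$ are holomorphic and nonzero on it.
Then $F_i$ extends to it, with poles at most along the coordinate hyperplanes.
There are no such poles, since $F_i$ is holomorphic near the origin.
\qed\vskip.3cm

\subsection{Weyl symmetry}\label{subsec: Weyl}

Write $\cQ_j:=D^{\Lambda_j}F_j=\sum_\mu h_{j,\mu}D^\mu$ for the value of $\bQ_j$ at $t=1$.
Put $\kappa_i:=(1-z_i)(1-z_i\inv)$.

\begin{lem}\label{lem: Weyl}
$h_{j,s_i\mu}=\kappa_i^{-(\mu,\alpha_i)}s_i(h_{j,\mu})$ for all $i,j\in I$ and $\mu\in\Lambda_j+\hQ$.
\end{lem}

\proof
Fix $i$.
Write $F_j=\sum_vy^vf_{j,v}(y_i)$, where $v$ runs over the elements of $\hQ_+$ without $\alpha_i$-component.
Let $d=-(v,\alpha_i)\ge0$.
We first show by induction on $v$ that
\begin{equation}\label{eq: degree}
f_{j,v}\text{ is a polynomial of degree at most }d+\delta_{ij}.
\end{equation}
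For $v=0$, equation \eqref{eq: bilinear} gives $f_{i,0}=1+y_i/\kappa_i$ and $f_{j,0}=1$ for $j\ne i$.

Let $v\ne0$.
For $j\ne i$, the right side of \eqref{eq: recursion} for $H_{j,v+k\alpha_i}$ vanishes when $k>d$, by induction.
For $j=i$, put $\phi(k)=z^vz_i^k+z^{-v}z_i^{-k}-2$.
When $k\ge d+2$, the coefficient of $y^vy_i^{k+1}$ in \eqref{eq: bilinear} reduces to
$$
\kappa_i\,\phi(k+1)H_{i,v+(k+1)\alpha_i}+\phi(k-1)H_{i,v+k\alpha_i}=0 .
$$
Suppose $H_{i,v+(d+2)\alpha_i}\ne0$ at a point of $\DD$ with $q\ne0$.
Then the ratio of consecutive coefficients of $f_{i,v}$ tends to $-z_i^2/\kappa_i\ne0$.
So $f_{i,v}$ has a finite radius of convergence, contrary to Lemma \ref{lem: entire}.
This proves \eqref{eq: degree}.

By \eqref{eq: degree}, $s_i$ maps the support of $\cQ_j$ into $\Lambda_j-\hQ_+$.
Apply to $\cQ_j$ the multiplicative operation
$$
fD^\mu\mapsto\kappa_i^{-(\mu,\alpha_i)}s_i(f)D^{s_i\mu}.
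$$
It commutes with $\sigma$ and fixes $D^\delta$.
So the images again solve \eqref{eq: quantum Q} at $t=1$.
Their leading terms are $D^{\Lambda_j}$, by the formulas for $f_{j,0}$.
By the uniqueness in Lemma \ref{lem: bilinear}, they are the $\cQ_j$.
\qed\vskip.3cm

\subsection{The initial condition}\label{subsec: Hua}

Let the operators above act on power series in $z$ by $D^\mu\cdot z^\gamma=t^{-(\mu,\gamma)}z^\gamma$.
The actions of $S_+^{\pm1}$ and $\bQ_i$ are defined, because their $v$-th coefficients are divisible by $z^v$.
Put
$$
\Omega:=S_+\cdot1=\sum_{(\gamma_k)_{k\ge1}}\frac{t^{\frac12\sum_{k,l}\min(k,l)(\gamma_k,\gamma_l)}}{\prod_k(t)_{\gamma_k}}\,z^{\sum k\gamma_k}.
$$
Hua's formula \cite{Hua} states that
$$
\Omega=\exp\Big(\sum_{k\ge1}\frac1k\,\frac{t^k}{1-t^k}\sum_{\alpha>0}A_\alpha(t^{-k})z^{k\alpha}\Big),
$$
where the $A_\alpha$ are the Kac polynomials of the quiver.
For an affine quiver, $A_\alpha(x)=1$ for a real root, $A_{k\delta}(x)=x+r$, and $A_\alpha=0$ otherwise (see \cite{Sch}).
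Thus the coefficients of $(D^\mu\cdot\Omega)/\Omega$ are regular at $t=1$, and its value there is
$$
\pi_\mu:=\prod_{\alpha>0}(1-z^\alpha)^{-(\mu,\alpha)A_\alpha(1)} .
$$
This product is holomorphic and nonzero on $\DD$, and meromorphic on $T\times\{0<|q|<1\}$.
It is multiplicative in $\mu$, and
$$
\pi_\delta=1,\qquad \pi_{\Lambda_0}=Z^\pert,\qquad s_i(\pi_\mu)=\kappa_i^{-(\mu,\alpha_i)}\pi_{s_i\mu}.
$$

\textit{Proof of Lemma \ref{lem: instanton}.}
Set $b_{i,v}:=H_{i,v}\,\pi_{\Lambda_i-v}$.
Part (1) follows from Lemmas \ref{lem: bilinear} and \ref{lem: entire}.

We have $P_{i,N}=\pi_{\Lambda_i}F_i(z^Ny)$ at $y_j=\pi_{-\alpha_j}$.
So the recursion in \eqref{eq: Q} follows from \eqref{eq: bilinear} and \eqref{eq: alpha}.
By \eqref{eq: conj}, $\bQ_i\cdot\Omega=\Omega$.
Dividing by $\Omega$ and setting $t=1$ gives $P_{i,0}=1$.
This proves (2).

By Lemma \ref{lem: Weyl}, the functions $B_\mu:=h_{0,\mu}\pi_\mu$ satisfy $B_{w\mu}=w(B_\mu)$ for $w\in\hW$.
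By Proposition \ref{prop: monopole}, $B_{\Lambda_0-n\delta}=Z^\pert Z_n$ for $n\ge0$, and it is zero for $n<0$.
For $v$ as in (3) we have $\Lambda_0-v=\mathsf t_\beta(\Lambda_0-n\delta)$, which is a weight of the basic representation when $n\ge0$.
This proves (3).

Each $b_{0,v}$ lies in $R_i$, and by \eqref{eq: degree} the sum defining $P_{0,N}$ converges in $R_i$.
For $i\ne0$ the reflection $s_i$ permutes its terms.
This proves (4).
\qed\vskip.3cm

\section{The state sum as a generalized minor: proof of Lemma \ref{lem: CS}}\label{sec: CS}

In \S\S\ref{subsec: Coxeter}--\ref{subsec: B} we construct two commuting operators $A$ and $B$ on the integrable representations of the affine Lie algebra.
Their minors solve the $Q$-system (\S\ref{subsec: minors}) and are units (\S\ref{subsec: units}).
The minor in the basic representation is the state sum (\S\ref{subsec: level one}).

\subsection{A lift of the Coxeter element}\label{subsec: Coxeter}

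Let $\fg$ be the complexified Lie algebra of $K$.
Let $\hg$ be the affine algebra built on $\fg[s^{\pm1}]$, with nilpotent subalgebras $\hn_\pm$ determined by the $\alpha_i$.
Let $v_\Lambda$ be the highest vector of the integrable module $L(\Lambda)$, and put $V=L(\Lambda_0)$.
We realize $\fg$ and $V$ by the Frenkel--Kac construction \cite[\S14.8]{Kac}, with the bimultiplicative cocycle
$$
\epsilon(\beta,\gamma)=(-1)^{\rk\beta\rk\gamma+\sum_m\sum_{j>j'}\beta^m_j\gamma^m_{j'}} .
$$
It has the required commutator $(-1)^{(\beta,\gamma)}$.

Let $f_\bj\in\fg$ be the standard root vector of weight $-\beta_\bj$, and let $\fg_1$ be the span of the $f_\bj$.
Let $\fl$ be the Levi subalgebra whose roots have rank zero.
For a root $\gamma$ of $\fl$ in the $m$-th slot, $\epsilon(\gamma,\beta_\bj)$ depends on $\bj$ only through $j_m$.
So $f_\bj\mapsto e_{j_1}\otimes e_{j_2}\otimes e_{j_3}$ identifies $\fg_1$ with $\cc^{p_1}\otimes\cc^{p_2}\otimes\cc^{p_3}$, and $\fl$ with the image of $\bigoplus\mathfrak{gl}_{p_m}$.

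For a line bundle $\ell=\cO(n_0;\bj)$ put $E_\ell:=f_\bj s^{n_0-1}$.
It has weight $-\ell$.
Define $Y_m\in\GL_{p_m}(\cc[s^{\pm1}])$ by $e_j\mapsto e_{j+1}$ for $j<p_m-1$ and $e_{p_m-1}\mapsto s\inv e_0$.
Then $Y_mE_\ell=E_{\ell(o_m)}$, so $sY_1Y_2Y_3$ sends $E_\ell$ to $E_{c\ell}$.

The element $sY_1Y_2Y_3$ is a loop in the normalizer of the maximal torus of the adjoint group.
It acts on the affine roots as $c$, since the line bundles span $\hQ$.
So it differs from any lift of $c_+c_-$ by a character of $\hQ$.
We may therefore choose a lift $\dot c$ of $c\in\hW$ to the Kac--Moody group with
$$
\Ad\dot c\,(E_\ell)=E_{c\ell}\qquad\text{for all }\ell .
$$
Let $\mathbf z$ act on vectors of weight $\nu$ by $e^\nu$, and put $A:=\mathbf z\,\dot c\inv$.
Then $AE_{c\ell}A\inv=z^\ell E_\ell$.

\subsection{An operator commuting with $A$}\label{subsec: B}

For $\ell=\cO(n_0;n_1,n_2,n_3)$ let $G_\ell:=\bar g_1(n_1)\bar g_2(n_2)\bar g_3(n_3)/\bar g_0(n_0)\in1+\fm$.
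Define
\begin{equation}\label{eq: Ek}
E^{(k)}:=A^k\Big(\sum_\ell G_\ell E_\ell\Big)A^{-k}=\sum_\ell z^{\Sigma_k\ell}\,G_{c^k\ell}\,E_\ell\qquad(k\in\zz).
\end{equation}
In terms of the fields $f_\bj(x)=\sum_nf_\bj s^{n-1}x^{-n}$, formula \eqref{eq: zl} gives
\begin{equation}\label{eq: field}
E^{(k)}=\frac1{g_0(k)}\sum_\bj\prod_{m=1}^3\frac{g_m(k+j_m)}{\omega_m^{[j_m]}}\;f_\bj(q^k).
\end{equation}
So $E^{(k)}$ is the value of the field of a single pure tensor in $\fg_1$, and its modes commute.
Hence the matrix coefficients of $\exp E^{(k)}$ between weight spaces are finite sums, on any tensor product of modules $L(\Lambda)$.
A pure tensor is conjugate to a root vector, so $(E^{(k)})^2=0$ on $V$.
We set
$$
B:=\cdots\exp E^{(-1)}\,\exp E^{(0)}\,\exp E^{(1)}\cdots,\qquad E:=\sum_\ell E_\ell .
$$

\begin{lem}\label{lem: B}
$(1)$ The matrix coefficients of $B$ between weight spaces converge in $R[q\inv]$.

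$(2)$ The coefficient of $\dot c\,v_{\Lambda_i}$ in $Bv_{\Lambda_i}$ lies in $R$.
Its constant term is the corresponding coefficient of $\exp E$.
\end{lem}

\proof
Let $v$ be a weight vector and $v^*$ a weight covector.
Expand $\langle v^*,Bv\rangle$ over the sequences $(\gamma_k)$, almost all zero, where the $k$-th factor lowers the weight by $\gamma_k$.
The total rank $n$ of the sequence is fixed.
By \eqref{eq: Ek}, the corresponding term lies in $z^\eta R$, where
\begin{equation}\label{eq: eta}
\eta=\sum_k\Sigma_k\gamma_k=\sum_{l\ge0}c^l\gamma_{>l}-\sum_{l\ge1}c^{-l}\gamma_{\le-l}.
\end{equation}
Here $\gamma_{>l}$ and $\gamma_{\le-l}$ denote partial sums.

The root spaces $\hg_{-\gamma}$ with $\rk\gamma>0$ span a subalgebra.
Choose $d$ and $d'$ such that $\hg_{-\gamma}$ kills $v$ when $\gamma$ has twist less than $d$, and kills $v^*$ when $\gamma$ has twist greater than $d'$.
Suppose that the term is nonzero.
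By the Poincar\'e--Birkhoff--Witt theorem, each $\gamma_{>l}$ is a sum of at most $n$ roots of positive rank and twist $\ge d$.
Likewise each $\gamma_{\le-l}$ is a sum of at most $n$ roots of positive rank and twist $\le d'$.

Insert these sums into \eqref{eq: eta}.
By Lemma \ref{lem: chamber} (3), $\eta$ becomes a sum of positive roots and of a bounded number of negative roots from a fixed finite set.
So the exponents $\eta$ lie in one translate of $\hQ_+$, and only finitely many nonzero terms have $\eta$ of bounded height.
This proves (1).

In the situation of (2) we can take $d=0$ and $d'=1$.
Then no negative root occurs.
So $\eta\in\hQ_+$, and $\eta=0$ only if $\gamma_k=0$ for all $k\ne0$.
\qed\vskip.3cm

By construction $B$ commutes with $A$.
Both commute with module homomorphisms, and both act factorwise on tensor products.

\subsection{The minor identity}\label{subsec: minors}

Let $h$ be $A^NB$ or $\dot c\inv\exp E$.
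Let $\Delta_\Lambda(h)$ be the coefficient of $v_\Lambda$ in $hv_\Lambda$.
It can be computed on any highest vector of weight $\Lambda$ in a tensor product, since such a vector generates $L(\Lambda)$.
This has two consequences.
First, $\Delta_{\Lambda+\Lambda'}=\Delta_\Lambda\Delta_{\Lambda'}$.
Second, let $M$ be a finite sum of weight spaces of a module which is stable under $\hn_+$, and let $\Lambda$ be the weight of its top exterior power.
If $h_M$ denotes the $M\times M$ block of $h$, then
\begin{equation}\label{eq: det}
\det h_M=\Delta_\Lambda(h).
\end{equation}

Take $M\subset L(\Lambda_i)$ to be the sum of the weight spaces $\Lambda_i$ and $s_i\Lambda_i$.
By Lemma \ref{lem: chamber} (2), $s_i\Lambda_i$ is $c\Lambda_i$ for even $i$ and $c\inv\Lambda_i$ for odd $i$.
So $M$ has the basis $v_{\Lambda_i},A^{\mp1}v_{\Lambda_i}$.
Since $h=A^NB$ commutes with $A$, formula \eqref{eq: det} becomes
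$$
\Delta_{\Lambda_i}(h)^2-\Delta_{\Lambda_i}(Ah)\,\Delta_{\Lambda_i}(A\inv h)=\Delta_{2\Lambda_i-\alpha_i}(h).
$$
On the one-dimensional module $L(-\delta)$, $B$ acts trivially and $A$ acts by $\zeta q$ for some $\zeta\in\cc^*$.
By \eqref{eq: alpha}, the elements
$$
P'_{i,N}:=e^{-N\Lambda_i}\Delta_{\Lambda_i}(A^NB)\in R[q\inv]
$$
therefore satisfy the recursion in Lemma \ref{lem: CS}.
Every non-constant term of $B$ changes the weight, so $P'_{i,0}=1$.

\subsection{The minors are units}\label{subsec: units}

By Lemma \ref{lem: B} (2), $P'_{i,1}$ lies in $R$ and has constant term $\Delta_{\Lambda_i}(\dot c\inv\exp E)$.
The next lemma shows that it is a unit.
The recursion then shows that every $P'_{i,N}$ is a unit of $R$.

\begin{lem}\label{lem: unit}
$\Delta_{\Lambda_i}(\dot c\inv\exp E)\ne0$ for all $i\in I$.
\end{lem}

\proof
For $m=1,2,3$ and $n\ne0$, let $h_{m,n}\in\fl[s^{\pm1}]$ be the element acting on $\fg_1[s^{\pm1}]$ as $Y_m^n$.
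These elements generate a Heisenberg algebra.
They commute with $\dot c$ and satisfy $[h_{m,n},E]=E$.
By Lemma \ref{lem: chamber} (1), $h_{m,n}$ lies in $\hn_-$ for $n>0$ and in $\hn_+$ for $n<0$.

Let $V^k\subset V$ be the sum of the weight spaces $\Lambda_0-\gamma$ with $\rk\gamma=k$.
By the Frenkel--Kac construction, $V^k$ is the tensor product of three irreducible level one modules of the algebras $\widehat{\mathfrak{sl}}_{p_m}$ and a Fock module for the centre of $\fl$.
The $h_{m,n}$ with $p_m\nmid n$ generate the principal Heisenberg subalgebra of $\widehat{\mathfrak{sl}}_{p_m}$.
The others are the nonzero modes of the centre of $\fl$.
So $V^k$ is an irreducible Fock module for the $h_{m,n}$ \cite[Theorem 14.6]{Kac}.

The operator $\dot c\inv E$ preserves $k$.
It is nonzero on $V^k$, because $E\dot c^kv_{\Lambda_0}=\dot c^kEv_{\Lambda_0}\ne0$.
An operator on a Fock module is determined up to a scalar by commutation relations of the above form \cite[Lemma 14.5]{Kac}.
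Hence on $V^k$
$$
\dot c\inv E=u_k\exp(h_-)\exp(h_+),\qquad u_k\in\cc^*,
$$
where $h_\pm$ is a formal linear combination of the $h_{m,n}$ lying in $\hn_\pm$.

Now let $M\subset V$ be the sum of the weight spaces $\Lambda_0-\gamma$ such that $\gamma$ has no $\alpha_i$-component.
It is $\hn_+$-stable, and it is a finite-dimensional module for the Levi subalgebra of the vertices $j\ne i$.
So its top exterior power has weight $d\Lambda_i$ modulo $\delta$, with $d>0$.
On $V$ we have $\dot c\inv\exp E=\dot c\inv E+\dot c\inv$.
The second summand lowers $k$, so it does not affect the determinant of the $M\times M$ block.
The operator $\exp(h_+)$ preserves $M$, and the blocks of $\exp(h_\pm)$ are unipotent.
Thus the determinant is a product of the numbers $u_k$.
The lemma follows from \eqref{eq: det}.
\qed\vskip.3cm

\subsection{The basic representation}\label{subsec: level one}

It remains to compute $P'_{0,N}$.
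We have $c^b\Lambda_0=\Lambda_0-\Sigma_b\alpha_0$.
By \eqref{eq: zl}, $P'_{0,N}$ is therefore the coefficient of $\dot c^Nv_{\Lambda_0}$ in
\begin{equation}\label{eq: level one}
\prod_{b=0}^{N-1}\frac{\omega_1^{[b]}\omega_2^{[b]}\omega_3^{[b]}}{\omega_0^{[b]}}\;\sum_{k_1<\dots<k_N}E^{(k_1)}\cdots E^{(k_N)}v_{\Lambda_0}.
\end{equation}
Insert \eqref{eq: field}, and put $x_a=q^{k_a}$.
The vector $\dot c^Nv_{\Lambda_0}$ is extremal.
It occurs in $f_{\bj^1}(x_1)\cdots f_{\bj^N}(x_N)v_{\Lambda_0}$ exactly when, for each $m$, the sequence $(j^a_m)_a$ is a rearrangement of the residues of $0,1,\dots,N-1$ modulo $p_m$.
Up to a nonzero constant depending only on $N$, its coefficient is then
$$
\prod_{a<a'}\epsilon(\beta_{\bj^a},\beta_{\bj^{a'}})(x_a-x_{a'})^{(\beta_{\bj^a},\beta_{\bj^{a'}})}
=\frac{\prod_{m=1}^3\Big((-1)^{\#\{a<a':\,j^a_m>j^{a'}_m\}}\prod_{a<a',\ j^a_m=j^{a'}_m}(x_a-x_{a'})\Big)}{\prod_{a<a'}(x_{a'}-x_a)} .
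$$
So the sum over the $\bj^a$ splits into three sums, one for each $m$.

The periodicity of $\bar g_m$ gives
$$
\frac{g_m(k_a+j+np_m)}{\omega_m^{[j+np_m]}}=x_a^n\,\frac{g_m(k_a+j)}{\omega_m^{[j]}} .
$$
Consider the determinant
$$
D_m:=\det\Big(\frac{g_m(k_a+b)}{\omega_m^{[b]}}\Big)_{1\le a\le N,\ 0\le b<N}.
$$
Take its Laplace expansion along the groups of columns with the same residue of $b$ modulo $p_m$.
Each minor that appears is a Vandermonde determinant with rescaled rows.
The expansion is exactly the $m$-th sum above, up to a sign depending only on $N$.
The same identity for $m=0$ gives $D_0=\prod_ag_0(k_a)\prod_{a<a'}(x_{a'}-x_a)$.

Hence the term of $(k_a)$ in the sum in \eqref{eq: level one} contributes a fixed constant times $D_1D_2D_3/D_0$.
The prefactor in \eqref{eq: level one} cancels the factors $\omega_m^{[b]}$.
Writing $k_{N+1-a}=\mu_a-a+1$, we obtain the $\mu$-th term of \eqref{eq: CS}.
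Therefore $P'_{0,N}\in\cc^*\cdot\CS_N$, and Lemma \ref{lem: CS} is proved.
\qed\vskip.3cm

\appendix

\section{The monopole formula for $\cM^K_n$: proof of Proposition \ref{prop: monopole}}\label{app: monopole}

Let $G=K_\cc$ and $n\ge1$.
We cover $\cM:=\cM^K_n$, up to codimension two, by two copies of an affine zastava space.
This parallels Teleman's description of Coulomb branches by two charts \cite{Te}.

\subsection{Zastava spaces and Coulomb branches}

Let $\cZ$ be the space of based maps of degree $n\delta$ from $\pp^1_x$ to the Kashiwara flag scheme of $\hg$.
It parametrizes $G$-bundles on $\pp^1_x\times\pp^1_u$ with $c_2=n$, framed along $x=\infty$ and $u=\infty$, with a based Borel reduction of degree zero along $u=0$.
Such a reduction exists exactly when the bundle is trivial on $u=0$, and it is then unique.
We use the following facts from \cite[\S2, \S15]{BFG}.

\begin{enumerate}
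\item[(a)]
Each vertical line carries Borel reductions at $u=0$ and $u=\infty$.
In the stack of bundles on $\pp^1$ with two such reductions, the complement of the open point is a divisor with components indexed by $I$.
The component $0$ consists of the nontrivial bundles.
Pulling back this divisor gives a map $\varpi\colon\cZ\to\aaa:=\prod_iS^{na_i}\cc$.
\item[(b)]
$\cZ$ is smooth and irreducible of dimension $2\dim\aaa$, and the fibres of $\varpi$ have dimension $\dim\aaa$.
\item[(c)]
$\varpi$ has the factorization property.
Let $\aaa^\circ$ be the space of ordered configurations $(x_{i,a})$ of distinct points.
Over $\aaa^\circ$, the space $\cZ$ becomes the product of $\aaa^\circ$ and a torus with coordinates $\xi_{i,a}$.
The coordinate $\xi_{i,a}$ depends only on the germ of the map at $x_{i,a}$.
\end{enumerate}

Let $\cA_0$ and $\cA_1$ be the Coulomb branch algebras of the affine quiver with dimension vector $n\delta$ and with framings $0$ and $\Lambda_0$.
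They are normal domains, free over $\cc[\aaa]$, and the graded character of $\cA_1$ is the sum \eqref{eq: monopole} \cite[\S2(iii), \S\S5--6]{BFN1}.

In \cite[\S3]{BFN2}, $\cZ$ is identified with $\operatorname{Spec}\cA_0$ over the open subset of $\aaa$ where at most two points collide.
The coordinate $\xi_{i,a}$ goes to the abelianized monopole operator of unit charge, up to a product of differences of the $x_{j,b}$.
By factorization this step involves only the root systems $A_1$, $A_1\times A_1$ and $A_2$.
It does not use the normality of the partial compactification, which is assumed there for the global affine statement.
The complement of the open subset has codimension two in $\aaa$.
By (b) and by freeness, so do its preimages on both sides.
Hence $\cc[\cZ]=\cA_0$.

Write the elements of $\cA_0$ as $f=\sum_\bk f_\bk(x)\xi^\bk$.
The algebra $\cA_1$ embeds in $\cA_0$, and the embedding becomes an isomorphism after inverting $\mathsf d:=\prod_ax_{0,a}$.
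At the generic point of $\mathsf d=0$ it is given by the abelian formula \cite[\S4(vi), \S5]{BFN1}.
A free module is determined in codimension one, so
\begin{equation}\label{eq: A1}
\cA_1\cong\{f\in\cA_0:\ \ord_{x_{0,a}=0}f_\bk\ge\pm k_{0,a}\text{ for all }a,\bk\}.
\end{equation}
Either sign may be used. The two choices correspond to the framing representation and its dual.

\subsection{Two charts}

We view $\cM$ as the smooth irreducible variety of $G$-bundles on $\pp^1_u\times\pp^1_v$ framed along $u=\infty$ and $v=\infty$.
Let $U$ (resp.\ $U'$) be the open set of bundles trivial on the line $u=0$ (resp.\ $v=0$).

The complement of $U\cup U'$ has codimension at least two.
Indeed, a divisor inside it would be a component of $\cM\setminus U$, and so would be stable under translations in $v$.
Its bundles would be nontrivial on every line $v=\mathrm{const}$.
This contradicts triviality on $v=\infty$.

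Blow up the points $(0,\infty)$ and $(\infty,0)$, and put $x=uv$.
The map $(x,u)$ from the blow-up to $\pp^1_x\times\pp^1_u$ contracts the proper transforms of $u=0$ and $u=\infty$.
A bundle descends along it exactly when it is trivial on these two curves.
Pulling back and descending thus gives an isomorphism $U\cong\cZ$, under which the line $v=0$ becomes the vertical line $x=0$.
Exchanging $u$ and $v$, and the two Borel subgroups, gives $U'\cong\cZ$.

Away from $x=0$, both maps $\varpi$ are computed on the same curves $uv=x$ with the same two reductions.
So they agree on a dense open set, after a relabelling of $I$ which fixes $0$.
They glue to a map $U\cup U'\to\aaa$.
By (a), $U\cap U'$ is the locus $\mathsf d\ne0$.
Hence $\cc[\cM]$ consists of the $f\in\cc[U]=\cA_0$ without pole along the divisor $U'\cap\{\mathsf d=0\}$.
By (b), this can be tested over $\aaa^\circ$.

Let $\nu_a$ be the order of vanishing along $x_{0,a}=0$ in the chart $U'$ over $\aaa^\circ$.
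A unit on a torus is a monomial times a unit of the base.
So the transition between the two charts is monomial in the torus coordinates, and
$$
\nu_a\Big(\sum f_\bk\xi^\bk\Big)=\min_\bk\big(\ord_{x_{0,a}=0}f_\bk+\nu_a(\xi^\bk)\big).
$$

Every bundle in $\cM$, in $U$ or not, defines a map from $\{x\ne0\}$ to the flag scheme.
By (c), $\xi_{j,b}$ therefore extends to a unit wherever $x_{j,b}\ne0$.
So $\nu_a(\xi_{j,b})=0$ for $(j,b)\ne(0,a)$.
By symmetry, $e:=\nu_a(\xi_{0,a})$ does not depend on $a$.

To find $e$, use the map $\cM\to S^n\cc$ which records the jumping lines $u=\mathrm{const}$.
The product of the $n$ points is a function on $\cM$.
Its divisor is the pull-back of the divisor of nontrivial bundles under restriction to $u=0$.
On $U'$ this is the divisor of $\mathsf d$, so the function has $\nu_a=1$.
On $U$ it is a unit, hence a monomial in $\xi$ times a unit of $\aaa^\circ$.
So $e$ divides $1$.
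Comparing with \eqref{eq: A1}, we get $\cc[\cM]\cong\cA_1$.

\subsection{Gradings}

The subtorus $t_1t_2=1$ of $T\times(\cc^*)^2$ fixes $x$.
It acts on $\cZ$ through the maximal torus of the affine group, so the $\xi_{i,a}$ transform by the affine simple roots, up to a common sign.
The character $Z_n$ is invariant under $W$ and under $t_1\leftrightarrow t_2$, and \eqref{eq: monopole} is invariant under diagram automorphisms fixing $0$.
We may therefore take the weight of $\xi_{i,a}$ to be $z_i$.

Scaling $v$ defines one more grading.
For it, and for the grading by $d$ in \eqref{eq: monopole}, the $x_{i,a}$ have degree $1$ and $\xi_{i,a}$ is homogeneous of a degree depending only on $i$.
So the two gradings differ by a linear function of the $z$-weight.
This proves the identity of Proposition \ref{prop: monopole} for formal characters.

The character of $\cc[\cM]$ converges absolutely on a nonempty open set, because this ring is the coordinate ring of the normalized Uhlenbeck space, which is a cone.
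On that set each geometric series in \eqref{eq: monopole} converges to its sum.
Hence the identity holds for rational functions.
\qed

\end{document}
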